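\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{specification}[thm]{Specification}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{alg}[thm]{Algorithm}
\numberwithin{equation}{section}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\poly}{poly}
\newcommand{\M}{\mathsf{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Computing the Complete CS Decomposition\\ at the Cost of a Matrix Product}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A deterministic algorithm is presented that computes the complete CS decomposition (CSD) of an $m$-by-$m$ unitary matrix to accuracy $\eps$. Its bit complexity is, up to a constant factor, that of multiplying two $m$-by-$m$ matrices of $\log(m/\eps)$-bit integers, under the usual regularity assumptions on the cost of multiplication. Nothing is assumed about the angles. A converse reduction shows that a faster algorithm would give faster matrix multiplication. The same bound holds for the Hermitian eigendecomposition and the SVD, for which earlier finite-precision algorithms were either cubic or randomized. A variant that runs in a single floating-point precision $u$ is backward stable and takes $O(m^{\alpha}+m^{2}\log\log(1/u))$ flops, for any $\alpha$ above the exponent of matrix multiplication.
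\end{abstract}

\section{Introduction}

Let an $m$-by-$m$ unitary matrix $X$ be partitioned into four blocks $X_{ij}$, with $X_{11}$ of size $p$-by-$q$. After transposing and exchanging block rows or columns, we may take $1\le q\le p$ and $p+q\le m$. The \emph{complete CS decomposition} (CSD) is
\begin{equation}\label{eq:csd}
X=(U_1\oplus U_2)\,\Gamma\,(V_1\oplus V_2)^*,\qquad
\Gamma=\left[\begin{array}{r|ccc}
C&S&0&0\\ 0&0&I_{p-q}&0\\ \hline -S&C&0&0\\ 0&0&0&I_{m-p-q}
\end{array}\right].
\end{equation}
Here $U_1,U_2,V_1,V_2$ are unitary of orders $p,m-p,q,m-q$, and $C=\diag(\cos\theta_i)$ and $S=\diag(\sin\theta_i)$ with $\theta_1,\dots,\theta_q\in[0,\frac\pi2]$.

Sutton \cite{sutton09} gave the first fully specified algorithm for (\ref{eq:csd}). He proved its steps correct in exact arithmetic and left an error bound for later work. This article determines what it costs to compute the CSD with such a bound. Norms are spectral unless marked otherwise, and $d(X)$ is the distance from $X$ to the unitary group, so that $d(X)\le\|X^*X-I\|$.

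\begin{specification}\label{spec:csd}
Given $X$ with $\|X\|\le2$, the integers $p,q$, and $0<\eps\le\frac12$, $\mathbf{csd}$ should return approximations, each within $\eps$, to unitary matrices $U_1,U_2,V_1,V_2$ and to numbers $\cos\theta_i,\sin\theta_i$ for which
\[
\|X-(U_1\oplus U_2)\Gamma(V_1\oplus V_2)^*\|\le d(X)+\eps .
\]
\end{specification}

The term $d(X)$ cannot be reduced, since the product is unitary. Our main result is that the specification can be met deterministically for the price of a constant number of matrix products, and that this price is necessary.

The CSD is obtained from a few Hermitian eigendecompositions. Each is computed in two phases that call one another recursively.
\begin{enumerate}
\item Phase I: Band reduction. A diagonal matrix plus a matrix of rank $\beta$ is transformed to a band matrix of width about $\beta/K$, for a large constant $K$.
\item Phase II: Diagonalization. The band matrix is diagonalized by divide and conquer. Each merge is a problem of the kind just described, with rank $\beta/K$.
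\end{enumerate}

\subsection{Fast versus cubic algorithms}

Algorithms for the first block column of (\ref{eq:csd}) go back to Stewart \cite{stewart} and Van Loan \cite{vanloan}. After \cite{sutton09}, Sutton proved the stability of simultaneous bidiagonalization \cite{sutton12} and gave a stable divide-and-conquer method \cite{sutton13}. These algorithms have cubic cost. Gawlik, Nakatsukasa, and Sutton \cite{gns} reduced the CSD stably to two polar decompositions and a Hermitian eigendecomposition, so fast eigensolvers are the relevant point of comparison.

Let $\omega$ be the exponent of matrix multiplication, let $\alpha>\omega$, and put $b=\lceil\log_2(m/\eps)\rceil$. Building on \cite{ddh,bgks}, Shah \cite{shah} diagonalizes a Hermitian matrix by a randomized algorithm with $O(m^\alpha b^2)$ flops on $O(b)$-bit numbers. Sobczyk \cite{sobczyk} gives a deterministic algorithm with $O(m^\alpha\log m+m^2b^{O(1)})$ operations in exact real arithmetic. In finite precision he obtains the tridiagonal form and the eigenvalues, but not a full diagonalization. We know of no earlier deterministic subcubic algorithm, with an analysis in finite precision, for the CSD, the SVD, or the Hermitian eigendecomposition.

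\subsection{Efficiency}

Let $\M(k,b)$ bound the number of bit operations needed to multiply two $k$-by-$k$ matrices of $b$-bit integers. Call the bound \emph{regular} if there are constants $\eta>0$ and $C_0$ such that
\begin{itemize}
\item $\M(k,b)/k^{2+\eta}$ is nondecreasing in $k$, and $\M(k,b)/b$ is nondecreasing in $b$;
\item $\M(3k,b)$ and $\M(k,3b)$ are at most $C_0\M(k,b)$.
\end{itemize}
By \cite{hvdh}, a constant multiple of $k^\alpha b\log(2b)$ is a regular bound for every $\alpha>\omega$. As in \cite{shah,sobczyk}, bit complexity means the total cost of the arithmetic operations and comparisons.

\begin{thm}\label{thm:main}
For every regular bound $\M$, a deterministic algorithm satisfies Specification~\ref{spec:csd} with $O(\M(m,b))$ bit operations, where $b=\lceil\log_2(m/\eps)\rceil$. The same bound holds for the Hermitian eigendecomposition and the SVD of a matrix of norm at most one with at most $m$ rows and columns, with residual at most $\eps$ and factors within $\eps$ of unitary matrices.
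\end{thm}

In particular $O(m^\alpha b\log b)$ bit operations suffice, against $O(m^\alpha b^3\log b)$ for the randomized eigensolver.

\begin{thm}\label{thm:converse}
The product of two $n$-by-$n$ matrices of $b$-bit integers can be found from one call to any algorithm satisfying Specification~\ref{spec:csd}, together with $O(n^2\M(1,b+\log n))$ further bit operations. The call has $m=6n$, $\log(1/\eps)=O(b+\log n)$, and $\|X^*X-I\|\le\eps$.
\end{thm}

\subsection{Numerical properties}

The algorithm of Theorem~\ref{thm:main} varies its word length. If all arithmetic must use one precision, a simpler variant is backward stable in the classical sense.

\begin{thm}\label{thm:stable}
For every $\alpha>\omega$ there are a constant $c_0$ and a deterministic algorithm with the following property. In floating-point arithmetic with unit roundoff $u\le\frac12m^{-c_0}$, it satisfies Specification~\ref{spec:csd} with $\eps=m^{c_0}u$ and takes $O(m^\alpha+m^2\log\log(1/u))$ flops. The same holds for the Hermitian eigendecomposition and the SVD.
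\end{thm}

These results are asymptotic. The constants are large, no implementation is reported, and nothing is claimed about the stability of the bulge-chasing iteration of \cite{sutton09}.

\subsection{Overview of the algorithm}

Sch\"onhage \cite{schonhage} tridiagonalizes a matrix quickly by halving its bandwidth $\log m$ times. When eigenvectors are wanted, each halving costs a full matrix product in the back transformation \cite{sbdh,sobczyk}. To remove this logarithm, we never form the transformations of Phase I.

Suppose that $D+ZHZ^*=V\Lambda V^*$, with $D$ diagonal and $Z$ having $\beta$ columns. Then
\[
(\lambda_j-d_i)V(i,j)=(ZHZ^*V)(i,j).
\]
So $V$ is determined by the thin matrix $V^*Z$, except where $\lambda_j$ is close to $d_i$. After the $d_i$ have been spread apart, each column has at most one such entry, and that entry can be recovered from the column sum. It is therefore enough to carry $\beta+1$ vectors through Phase I. The division loses accuracy, and we compensate by tripling the word length at each level of the recursion. This multiplies the cost of a level by a fixed constant, while the narrower band divides it by $K^\eta$. For large $K$ the costs decrease geometrically.

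The recovery step and the resulting recursion appear to be new, as does the precision schedule for the secular equation in Section~\ref{sec:secular}. The other ingredients are known and are credited where they are used.

\subsection{Overview of the article}

\begin{center}
\begin{tabular}{rl}
\hline
Section & Title\\
\hline
2 & Phase I: Algorithm $\mathbf{reduce}$\\
3 & Reviewing and extending the rank-one step\\
4 & Phase II: Algorithms $\mathbf{band}$ and $\mathbf{update}$\\
5 & Algorithm $\mathbf{csd}$\\
6 & On numerical stability\\
7 & On optimality\\
\hline
\end{tabular}
\end{center}
Two technical lemmas are proved in the appendix.

\section{Phase I: Algorithm $\mathbf{reduce}$}\label{sec:reduce}

\subsection{Arithmetic}

At \emph{precision} $u$, each real operation $+,-,\times,/,\sqrt{\ }$ has relative error at most $u$, comparisons are exact, and there is no overflow or underflow. Two cost models are treated together. In each, $\mu(k)$ denotes the cost of a matrix product of order $k$.
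\begin{itemize}
\item In the \emph{flop model}, $\mu(k)=k^\alpha$. For every $\alpha>\omega$ there is a multiplication algorithm with $O(k^\alpha)$ flops and error at most $k^{O(1)}u\|A\|\|B\|$ \cite{ddhk}.
\item In the \emph{bit model}, $u=2^{-b}$ and $\mu(k)=\M(k,b)$. Matrices are stored in fixed point, as multiples of $u$. A product is an exact integer product followed by rounding. Floating-point numbers occur only inside scalar computations, where their exponents have $O(\log n+\log b)$ bits in a problem of order $n$. A scalar operation costs $O(\M(1,b))$ \cite{bz}.
\end{itemize}
In both models a scalar operation costs $O(\mu(1))$, and a product has error at most $k^{O(1)}u(1+\|A\|)(1+\|B\|)$. Moreover $\mu(k)/k^{2+\eta}$ is nondecreasing for some $\eta>0$, so
\begin{equation}\label{eq:geom}
\sum_{k=1,2,4,\dots;\ k\le n}(n/k)^2\mu(k)=O(\mu(n)).
\end{equation}

The symbol $\poly(n)$ stands for a bound $Cn^c$ in which $C$ and $c$ depend only on the multiplication routine. We assume that $u$ is below a sufficiently small $1/\poly(n)$. Several error bounds below obey a recurrence
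\begin{equation}\label{eq:rec}
E(k)\le C\,E(\lceil k/2\rceil)+\poly(n)\,e,\qquad k\le n,
\end{equation}
with an \emph{absolute} constant $C$ and an initial value at most $\poly(n)e$. The depth is logarithmic, so $E(n)\le\poly(n)e$. Hermitian matrices are stored by their lower triangles, and blocks known to vanish are stored as exact zeros.

\begin{defn}
A pair $(V,\Lambda)$, with $\Lambda$ real and diagonal, is an \emph{$e$-diagonalization} of a Hermitian matrix $A$ if some unitary $V_0$ satisfies $\|V-V_0\|\le e$ and $\|A-V_0\Lambda V_0^*\|\le e$.
\end{defn}

The recursive QR factorization of Elmroth and Gustavson \cite{eg} was shown to be fast and stable in \cite{ddh}. A proof for the present models is in Appendix~\ref{app:qr}.

\begin{lem}\label{lem:qr}
Let $A$ be $r$-by-$s$ with $r\ge s$ and $\|A\|=O(1)$. At cost $O(\mu(r))$ one can compute an $r$-by-$r$ matrix $Q$ and an upper triangular $R$ such that $\|Q-Q_0\|$ and $\|A-Q_0R\|$ are at most $\poly(r)u$ for some unitary $Q_0$.
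\end{lem}

\subsection{Block rotations}

Let $\beta\le n$ be powers of two, and partition matrices of order $n$ into $N=n/\beta$ block rows and columns. A Hermitian matrix is \emph{$(\beta,s)$-banded} if its $(i,j)$ block vanishes whenever $|i-j|>s$. A \emph{rotation} acts on two consecutive block rows. It comes from the QR factorization of two stacked blocks and annihilates the lower one. Every rotation is applied to both sides of the current Hermitian matrix, and only nonzero blocks are touched.

The next two routines are block forms of the bulge-chasing schemes of Schwarz \cite{schwarz} and of Gragg and Harrod \cite{gh}.

\begin{alg}[$\mathbf{narrow}$]
The input is $(\beta,s)$-banded with $s\ge2$. For $j=1,\dots,N-s$, perform the following \emph{sweep}.
\begin{enumerate}
\item Rotate block rows $j+s-1$ and $j+s$ to annihilate block $(j+s,j)$.
\item For $i=j+2s,j+3s,\ldots$ up to $N$, rotate block rows $i-1$ and $i$ to annihilate block $(i,i-s-1)$.
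\end{enumerate}
\end{alg}

\begin{alg}[$\mathbf{gather}$]
The input is a diagonal matrix and an $n$-by-$\beta$ matrix $Z$. Rotations are also applied to the left of $Z$. For $j=N-1,\dots,1$, do the following.
\begin{enumerate}
\item Rotate block rows $j$ and $j+1$ to annihilate block $j+1$ of $Z$.
\item For $i=j+2,\dots,N$, rotate block rows $i-1$ and $i$ to annihilate block $(i,i-2)$.
\end{enumerate}
\end{alg}

\begin{lem}\label{lem:chase}
Algorithm $\mathbf{narrow}$ produces a $(\beta,s-1)$-banded matrix. Algorithm $\mathbf{gather}$ produces a $(\beta,1)$-banded matrix and leaves $Z$ zero outside its first block. Each uses $O(N^2)$ rotations, and a rotation touches $O(s)$ blocks in the first case and $O(1)$ in the second.
\end{lem}

\begin{proof}
Before sweep $j$ of $\mathbf{narrow}$, the first $j-1$ block columns have the reduced width. Hence each rotation combines two block rows that vanish to the left of the column being treated, and no zero there is lost. Applied on the right, it mixes block columns $i-1$ and $i$. The only new block below the band is $(i+s,i-1)$, which the next rotation removes.

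Before step $j$ of $\mathbf{gather}$, the matrix is the direct sum of $j$ diagonal blocks and a block tridiagonal matrix, and $Z$ vanishes below block $j+1$. The first rotation creates a bulge at $(j+2,j)$. The remaining rotations chase it away, and they act on rows in which $Z$ is now zero.
\end{proof}

\subsection{The algorithm}

Fix a power of two $K\ge2$, to be chosen in Section~\ref{sec:phase2}, and write $\beta'=\max(1,\beta/K)$.

\begin{specification}\label{spec:reduce}
Let $A=D+ZHZ^*$, where $D$ is real diagonal, $Z$ is $n$-by-$\beta$, $H$ is Hermitian, and all three have norm $O(1)$. Let $Y$ be $n$-by-$(\beta+1)$ with $\|Y\|\le\poly(n)$. At cost $O((n/\beta)^2\mu(\beta))$, $\mathbf{reduce}$ should return a $(\beta',1)$-banded $T$ and a matrix $\hat Y$ such that, for some unitary $Q_0$,
\[
\|A-Q_0TQ_0^*\|\le\poly(n)u,\qquad\|\hat Y-Q_0^*Y\|\le\poly(n)u .
\]
\end{specification}

\begin{alg}[$\mathbf{reduce}$]
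Apply every rotation below to the left of $Y$ as well.
\begin{enumerate}
\item Run $\mathbf{gather}$ on $D$ and $Z$. Add $Z_1HZ_1^*$ to the leading block, where $Z_1$ is what remains of $Z$.
\item Regard the result as $(\beta',2\beta/\beta'-1)$-banded, and run $\mathbf{narrow}$ until it is $(\beta',1)$-banded.
\end{enumerate}
\end{alg}

\begin{thm}
Algorithm $\mathbf{reduce}$ satisfies Specification~\ref{spec:reduce}.
\end{thm}

\begin{proof}
The structure of $T$ follows from Lemma~\ref{lem:chase}. By Lemma~\ref{lem:qr}, each computed rotation acts as an exact unitary transformation followed by a perturbation of norm $\poly(n)u$. There are $O(n^3)$ rotations, and their errors add. Step 1 costs $O((n/\beta)^2\mu(\beta))$. Step 2 has $O(K)$ passes, each with $O((n/\beta')^2)$ rotations of cost $O(K\mu(\beta'))$. Finally, $\mu(\beta')/\beta'^2\le\mu(\beta)/\beta^2$ and $K$ is constant.
\end{proof}

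\section{Reviewing and extending the rank-one step}\label{sec:secular}

The recursion ends with a rank-one modification of a diagonal matrix. Gu and Eisenstat \cite{ge} showed how to diagonalize such a matrix stably once its eigenvalues are known accurately enough. We add a root finder with a worst-case bound, which performs almost all of its iterations on short numbers.

\begin{specification}\label{spec:secular}
Given a real diagonal $D$ of order $n$ and a vector $z$, with $\|D\|\le6$ and $\|z\|\le2$, $\mathbf{secular}$ should return an $O(n^3u)$-diagonalization of $D+zz^*$. It should take $O(n^2(\log n+\log\log(1/u)))$ flops or, when $u=2^{-b}$, $O(n^2\log(2n)\M(1,b))$ bit operations.
\end{specification}

Let $\zeta$ be a power of two of order $n^2u$, with a sufficiently large absolute constant in front. Divide the matrix by $16$, sort the $d_i$, and remove the phases of the $z_i$ by a diagonal unitary similarity. Then replace each $z_i$ by $\max(z_i,\zeta)$ and, for $i=2,\dots,n$ in turn, replace $d_i$ by $\max(d_i,d_{i-1}+2\zeta)$. This perturbs the matrix by $O(n\zeta)$ and arranges that
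\begin{equation}\label{eq:generic}
z_i\ge\zeta,\qquad d_{i+1}-d_i\ge\zeta,\qquad\|z\|\le1,\qquad|d_i|\le1 .
\end{equation}
No deflation is needed afterwards. The eigenvalues $\lambda_j\in(d_j,d_{j+1})$, with $d_{n+1}=\infty$, are the zeros of $1+\sum_iz_i^2/(d_i-x)$.

\begin{lem}\label{lem:root}
Assume (\ref{eq:generic}). For each $j$ one can compute $\hat\lambda_j\in(d_j,d_{j+1})$, stored as an unevaluated sum $d_k\pm\tau$, such that every difference $\hat\lambda_j-d_i$ can be evaluated with relative error $O(u)$ and
\begin{equation}\label{eq:root}
|\hat\lambda_j-\lambda_j|\le C_*\,nu\,\frac{|\lambda_j-d_i|}{z_i}\qquad\text{for all }i.
\end{equation}
The constant $C_*$ is absolute and does not depend on the constant in $\zeta$. One root costs $O(n(\log n+\log\log(1/u)))$ flops, or $O(n\log(2n)\M(1,b))$ bit operations.
\end{lem}

The proof is in Appendix~\ref{app:root}.

\begin{alg}[$\mathbf{secular}$]\ 
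\begin{enumerate}
\item Arrange (\ref{eq:generic}), and compute $\hat\lambda_1,\dots,\hat\lambda_n$ by Lemma~\ref{lem:root}.
\item Compute $\hat z_i=\bigl(\prod_j(\hat\lambda_j-d_i)\big/\prod_{j\ne i}(d_j-d_i)\bigr)^{1/2}$ for each $i$.
\item Let column $j$ of $V$ be the vector $(\hat z_i/(d_i-\hat\lambda_j))_i$, normalized. Undo the scaling, the sorting, and the phases.
\end{enumerate}
\end{alg}

\begin{thm}
Algorithm $\mathbf{secular}$ satisfies Specification~\ref{spec:secular}.
\end{thm}

\begin{proof}
The argument follows \cite{ge}. Let $\hat z$ be the exact value of the formula in step 2. It is real and positive by interlacing. The polynomials $\det(D+\hat z\hat z^T-xI)$ and $\prod_j(\hat\lambda_j-x)$ have the same leading coefficient and agree at $d_1,\dots,d_n$, so they are equal. Thus step 3 describes the exact eigenvectors of $D+\hat z\hat z^T$. Their entries are computed with relative error $O(nu)$, so $V$ is within $O(n^{3/2}u)$ of the exact eigenvector matrix.

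The formula of step 2, with $\lambda_j$ in place of $\hat\lambda_j$, gives $z_i$. Hence $\hat z_i^2/z_i^2=\prod_j(\hat\lambda_j-d_i)/(\lambda_j-d_i)$. Choose $\zeta\ge2C_*n^2u$. Then (\ref{eq:root}) gives $|\hat z_i^2/z_i^2-1|\le2C_*n^2u/z_i$, and so $|\hat z_i-z_i|\le2C_*n^2u$. The total perturbation of the matrix is $O(n^3u)$. Steps 2 and 3 take $O(n^2)$ operations.
\end{proof}

\section{Phase II: Algorithms $\mathbf{band}$ and $\mathbf{update}$}\label{sec:phase2}

An \emph{update problem} of order $n$ and width $\beta$ is a matrix $D+ZHZ^*$ in which $\beta\le n$ are powers of two, $D$ is real diagonal, $Z$ is $n$-by-$\beta$, $H$ is Hermitian, and
\[
\|D\|\le6,\qquad\|Z\|\le2,\qquad\|H\|\le6 .
\]
When $\beta=1$ we require $H=1$.

\subsection{From band matrices to update problems}

The following is Cuppen's method \cite{cuppen} in block form; see also \cite{arbenz}.

\begin{alg}[$\mathbf{band}$]
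The input is a $(\beta,1)$-banded $T$ of order $n$.
\begin{enumerate}
\item If $n=\beta=1$, return $(1,T)$. If $n=\beta>1$, solve the update problem with $(D,Z,H)=(0,I,T)$ and return the result.
\item Otherwise let $h=n/(2\beta)$, and let $F$ be block $(h+1,h)$ of $T$. Let $Z$ have $I$ in block $h$, $F$ in block $h+1$, and zeros elsewhere. Write $T=(T_1\oplus T_2)+ZZ^*$.
\item Recursively compute $(V_i,\Lambda_i)$ from $T_i$, and form $\tilde Z=(V_1\oplus V_2)^*Z$.
\item Solve the update problem $(\Lambda_1\oplus\Lambda_2)+\tilde Z\tilde Z^*$ to obtain $(V_3,\Lambda)$. Return $\Lambda$ and $V=(V_1\oplus V_2)V_3$, leaving the product unevaluated.
\end{enumerate}
\end{alg}

\begin{lem}\label{lem:band}
Let $\|T\|\le1$. Suppose that every update problem of width $\beta$ and order $k\le n$ is solved with an $e$-diagonalization at cost at most $ak^2$, where $e\ge u$ is below a sufficiently small $1/\poly(n)$. Then $\mathbf{band}$ returns a $\poly(n)e$-diagonalization of $T$ at cost
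\[
2an^2+O((n/\beta)^2\mu(\beta)).
\]
The factored $V^*$ can be applied to $\beta$ unit vectors at cost $O((n/\beta)^2\mu(\beta))$, with rounding error $\poly(n)u$.
\end{lem}

\begin{proof}
The factors of $V$ form at most $1+\log_2n$ nearly unitary layers, and the layer for order $k$ consists of $n/k$ dense matrices of order $k$. Applying all of them takes $\sum_k(n/k)(k/\beta)^2\le2(n/\beta)^2$ products of order $\beta$. This proves the last claim. Since $\sum_k(n/k)k^2\le2n^2$, the bound on the total cost follows.

Over the whole recursion, a diagonal block of $T$ loses at most one $I$ and one $FF^*$. So, up to rounding, every matrix in the recursion has norm at most $5$, and $\|Z\|\le\sqrt2$. The update problems therefore meet their norm constraints as long as the errors are small.

Let $E(k)$ bound the error at order $k$, and let $W$ be the direct sum of the unitary matrices approximated by $V_1$ and $V_2$. Then $\tilde Z$ is within $O(E(k/2))+\poly(n)u$ of $W^*Z$. The same bound holds for the distance from $T$ to $W((\Lambda_1\oplus\Lambda_2)+\tilde Z\tilde Z^*)W^*$. Step 4 adds $O(e)$, so $E$ satisfies (\ref{eq:rec}).
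\end{proof}

\subsection{Algorithm specification}

The rest of this section uses the bit model. Let $n_0$ be the order of the outermost problem, and let $b_0=c_1\log_2(2n_0)$ for a sufficiently large constant $c_1$.

\begin{specification}\label{spec:update}
Given an update problem of order $n\le n_0$ and an integer $b\ge b_0$, $\mathbf{update}$ should return a $2^{-b}$-diagonalization, with $V$ stored as a dense matrix.
\end{specification}

\subsection{The algorithm}

\begin{alg}[$\mathbf{update}$]
If $\beta=1$, run $\mathbf{secular}$ with $u=2^{-2b}$. Otherwise put $u=2^{-3b}$ and $\gamma=2^{-b}/(4n)$, and proceed as follows.
\begin{enumerate}
\item Visit the $d_i$ in increasing order, raising each by the least amount that puts it at least $3\gamma$ above its predecessor. Let $A=D+ZHZ^*$ with the new $D$.
\item Run $\mathbf{reduce}$ with $Y=[\,Z\ \ \mathbf 1\,]$, where $\mathbf 1$ is the vector of ones, to obtain $T$ and $\hat Y$.
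\item Run $\mathbf{band}$ on $T/32$, solving its update problems by $\mathbf{update}$ with $3b$ in place of $b$. Rescale to obtain $(V_T,\Lambda)$, and compute $[\,G\ \ y\,]=V_T^*\hat Y$.
\item Form $L=ZHG^*$. Whenever $|\lambda_j-d_i|\ge\gamma$, set $V(i,j)=L(i,j)/(\lambda_j-d_i)$.
\item If an entry $V(i,j)$ is still undefined, set $V(i,j)=\bar y_j-\sum_{i'\ne i}V(i',j)$.
\end{enumerate}
\end{alg}

\begin{thm}\label{thm:update}
Algorithm $\mathbf{update}$ satisfies Specification~\ref{spec:update}.
\end{thm}

\begin{proof}
We use induction on $\beta$. For $\beta=1$ the error is $O(n^32^{-2b})\le2^{-b}$.

Let $\beta>1$. Step 1 changes the matrix by at most $3n\gamma=\frac342^{-b}$, and $\|A\|\le31$, so $\|T\|\le32$. The update problems in step 3 have width $\beta'<\beta$. By induction, Lemma~\ref{lem:band} applies with $e=2^{-3b}$. Together with Specification~\ref{spec:reduce}, it gives a single unitary $V_0$ and a number $e'=\poly(n)2^{-3b}$ such that
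\[
\|A-V_0\Lambda V_0^*\|\le e',\qquad\|G-V_0^*Z\|\le e',\qquad\|y-V_0^*\mathbf 1\|\le e' .
\]
The first inequality says that $DV_0+ZHZ^*V_0$ is within $e'$ of $V_0\Lambda$. With the second, it gives
\[
|(\lambda_j-d_i)V_0(i,j)-L(i,j)|\le\poly(n)e' .
\]
So every entry set in step 4 is within $\poly(n)e'/\gamma$ of the corresponding entry of $V_0$.

The $d_i$ are $3\gamma$ apart, so step 4 leaves at most one entry of each column undefined. By the third inequality, $\bar y_j$ is within $e'$ of $\sum_iV_0(i,j)$. Hence the entries set in step 5 also have error $\poly(n)e'/\gamma$. Altogether
\[
\|V-V_0\|\le\poly(n)2^{-2b}\le2^{-b}.
\]
Also $e'\le\frac142^{-b}$, so the residual for the original matrix is at most $2^{-b}$.
\end{proof}

No separation of the eigenvalues $\lambda_j$ was needed. They may be clustered, and $V_0$ may be highly sensitive to $A$, but $G$ and $y$ refer to the same $V_0$.

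\begin{thm}\label{thm:cost}
If $K^\eta\ge4C_0$, then $\mathbf{update}$ solves a problem of order and width $n_0$ with $O(\M(n_0,b))$ bit operations.
\end{thm}

\begin{proof}
Let $a(\beta,b)$ be the maximum of $\text{cost}/n^2$ over problems of width $\beta$ and order $n\le n_0$. Forming $L$ takes $O((n/\beta)^2)$ products of order $\beta$. Step 1 and the rest of steps 4 and 5 take $O(n^2)$ scalar operations. By Specifications~\ref{spec:reduce} and~\ref{spec:secular} and Lemma~\ref{lem:band},
\[
a(\beta,b)\le2a(\beta',3b)+C\,\frac{\M(\beta,b)}{\beta^2}\quad(\beta>1),\qquad
a(1,b)\le C\log(2n_0)\M(1,b),
\]
where $C$ may depend on $K$. The width reaches one after $\ell=\lceil\log_Kn_0\rceil$ levels. Since $\M(k,3^lb)\le C_0^l\M(k,b)$,
\[
a(n_0,b)\le C\sum_{l<\ell}(2C_0)^l\,\frac{\M(n_0K^{-l},b)}{(n_0K^{-l})^2}+C(2C_0)^\ell\log(2n_0)\M(1,b).
\]
By regularity, term $l$ of the sum is at most $(2C_0K^{-\eta})^l\M(n_0,b)/n_0^2\le2^{-l}\M(n_0,b)/n_0^2$. For the last term, note that
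\[
(2C_0)^\ell\le2^{-\ell}K^\eta n_0^\eta,\qquad\log(2n_0)=O(2^\ell),\qquad n_0^\eta\M(1,b)\le\M(n_0,b)/n_0^2 .
\]
Hence $a(n_0,b)=O(\M(n_0,b)/n_0^2)$.
\end{proof}

\begin{cor}\label{cor:eig}
An $\eps$-diagonalization of a Hermitian $A$ of order $n$ with $\|A\|\le1$ can be computed with $O(\M(n,\lceil\log_2(n/\eps)\rceil))$ bit operations.
\end{cor}

\begin{proof}
Pad $A$ to $A\oplus3I$, of order a power of two $n_0$ with $2\le n_0\le2n$. Solve the update problem $(0,I,A\oplus3I)$ with $b=O(\log(n/\eps))$, obtaining an $e$-diagonalization with $e$ a small multiple of $\eps$.

It remains to remove the padding. By Weyl's inequality, exactly $n$ of the $\lambda_j$ are below $2$. Collect them in $\Lambda_1$, and let $\left[\begin{smallmatrix}W_1\\W_2\end{smallmatrix}\right]$ be the corresponding columns of $V_0$, with $W_1$ square. Then $\|W_2(3I-\Lambda_1)\|\le e$, so $\|W_2\|\le e$ and $W_1$ is within $e^2$ of a unitary matrix. Also $\|AW_1-W_1\Lambda_1\|\le e$. The corresponding parts of $V$ and $\Lambda$ therefore form an $O(e)$-diagonalization of $A$.
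\end{proof}

\section{Algorithm $\mathbf{csd}$}\label{sec:csd}

This section applies to both cost models. Let $\mathbf{eig}$ be any routine that returns an $e$-diagonalization, where $e\ge u$ is below a sufficiently small $1/\poly(m)$. Its inputs are scaled by a constant as needed. We write $A\approx B$ for $\|A-B\|\le\poly(m)e$, and this relation is chained only a bounded number of times.

If $f$ is real and 1-Lipschitz, then Hermitian matrices satisfy
\begin{equation}\label{eq:lip}
\|f(A)-f(B)\|_F\le\|A-B\|_F .
\end{equation}
Indeed, if $(a_i,x_i)$ and $(b_j,y_j)$ are orthonormal eigenpairs of $A$ and $B$, then $x_i^*(f(A)-f(B))y_j=(f(a_i)-f(b_j))x_i^*y_j$, and likewise with $f$ replaced by the identity. So $A\approx B$ implies $f(A)\approx f(B)$.

Two utility routines are needed.
\begin{itemize}
\item $\mathbf{abs}(A)$ applies $\mathbf{eig}$ to $\left[\begin{smallmatrix}0&A\\A^*&0\end{smallmatrix}\right]$ and returns the trailing diagonal block of $V|\Lambda|V^*$. The absolute value of that matrix is $|A^*|\oplus|A|$, where $|A|=(A^*A)^{1/2}$. By (\ref{eq:lip}), $\mathbf{abs}(A)\approx|A'|$ whenever $A\approx A'$.
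\item $\mathbf{align}(B)$ returns the square factor $Q$ of Lemma~\ref{lem:qr}, with phases chosen so that $R$ has a nonnegative diagonal.
\end{itemize}
The next lemma is a form of Van Loan's observation \cite{vanloan} that a QR factorization can diagonalize a matrix with nearly orthogonal columns. It permits arbitrarily short columns.

\begin{lem}\label{lem:align}
Let $B\approx W\Sigma$, where $W$ is $r$-by-$s$ with orthonormal columns, $r\le m$, and $\Sigma=\diag(\sigma_j)$ with $O(1)=\sigma_1\ge\dots\ge\sigma_s\ge0$. Then $Q=\mathbf{align}(B)$ satisfies $B\approx Q\left[\begin{smallmatrix}\Sigma\\0\end{smallmatrix}\right]$.
\end{lem}

\begin{proof}
Complete $W$ to a unitary $W'$ and put $P=Q_0^*W'$. Then $R$ is within some $e'=\poly(m)e$ of $P\left[\begin{smallmatrix}\Sigma\\0\end{smallmatrix}\right]$. Because $R$ is triangular, $\sigma_l|P(i,l)|\le e'$ for $i>l$.

Fix $j\le s$. The ordering of the $\sigma_l$ gives $\sigma_j\|P(j{:}r,1{:}j-1)\|_F\le re'$. The two off-diagonal blocks of a unitary matrix with square diagonal blocks have equal Frobenius norms, so $\sigma_j\|P(1{:}j-1,j)\|\le re'$. Thus the off-diagonal part of column $j$ of $R$ has norm $O(re')$. The whole column has norm within $e'$ of $\sigma_j$, and $R(j,j)\ge0$. Hence $R(j,j)=\sigma_j+O(re')$.
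\end{proof}

\begin{alg}[$\mathbf{svd}$]
Given $A$ with at least as many rows as columns, compute $(V,\Lambda)=\mathbf{eig}(\mathbf{abs}(A))$ with the eigenvalues in decreasing order. Return $V$, $\Sigma=\max(\Lambda,0)$, and $U=\mathbf{align}(AV)$.
\end{alg}

To verify it, take a polar decomposition $A=W|A|$. Since $|A|\approx V_0\Sigma V_0^*$, we have $AV\approx(WV_0)\Sigma$. Lemma~\ref{lem:align} gives $A\approx U\left[\begin{smallmatrix}\Sigma\\0\end{smallmatrix}\right]V^*$.

In the driver below, the difference of absolute values in step 2 is due to \cite{gns}, and the formula for $V_2$ follows \cite{sutton13}. For $t\in[-1,1]$ define
\[
c(t)=\tfrac12\bigl(\sqrt{2-t^2}-t\bigr),\qquad s(t)=\tfrac12\bigl(\sqrt{2-t^2}+t\bigr),
\]
and extend both functions continuously by constants outside that interval. Both are 1-Lipschitz, $c$ is nonincreasing, and $s$ is nondecreasing. If $t=\sin\theta-\cos\theta$ with $\theta\in[0,\frac\pi2]$, then $c(t)=\cos\theta$ and $s(t)=\sin\theta$.

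\begin{alg}[$\mathbf{csd}$]\ 
\begin{enumerate}
\item Compute $(U,\Sigma,V)=\mathbf{svd}(X)$ and put $\hat X=UV^*$.
\item Compute $(V_1,\Lambda)=\mathbf{eig}(\mathbf{abs}(\hat X_{21})-\mathbf{abs}(\hat X_{11}))$ with the eigenvalues in increasing order. Put $C=c(\Lambda)$ and $S=s(\Lambda)$.
\item Put $U_1=\mathbf{align}(\hat X_{11}V_1)$. Apply $\mathbf{align}$ to $-\hat X_{21}V_1$ with its columns reversed, and reverse the first $q$ columns of the result to obtain $U_2$.
\item Split $\Gamma=[\,\Gamma_1\ \ \Gamma_2\,]$ after column $q$, and put $V_2=[\,\hat X_{12}^*\ \ \hat X_{22}^*\,](U_1\oplus U_2)\Gamma_2$.
\end{enumerate}
\end{alg}

\begin{thm}\label{thm:csd}
Algorithm $\mathbf{csd}$ satisfies Specification~\ref{spec:csd} with $\eps=\poly(m)e$. It makes five calls to $\mathbf{eig}$, of order at most $2m$, and its other work costs $O(\mu(m))$.
\end{thm}

\begin{proof}
The cost is clear. Let $U_0,V_0$ be the unitary matrices approximated in step 1, and put $P=U_0V_0^*\approx\hat X$. The matrix $X'=U_0\Sigma V_0^*$ satisfies $X'\approx X$ and $\|X'-P\|=\max_i|\sigma_i-1|=d(X')$. Hence
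\begin{equation}\label{eq:polar}
\|X-P\|\le d(X)+\poly(m)e .
\end{equation}

Since $|P_{11}|^2+|P_{21}|^2=I$, there is a Hermitian $\Theta$ with spectrum in $[0,\frac\pi2]$ such that $|P_{11}|=\cos\Theta$ and $|P_{21}|=\sin\Theta$. Put $\Delta=\sin\Theta-\cos\Theta$. Step 2 gives $\Delta\approx W\Lambda W^*$ for a unitary $W\approx V_1$. By (\ref{eq:lip}),
\[
|P_{11}|=c(\Delta)\approx WCW^*,\qquad|P_{21}|=s(\Delta)\approx WSW^* .
\]
Both blocks have at least $q$ rows, so $P_{i1}=W_i|P_{i1}|$ with $W_i$ having orthonormal columns. Therefore $\hat X_{11}V_1\approx(W_1W)C$ and $-\hat X_{21}V_1\approx(-W_2W)S$. The diagonal of $C$ is nonincreasing and that of $S$ is nondecreasing. Applying Lemma~\ref{lem:align} to both matrices in step 3 gives
\[
P\begin{bmatrix}V_1\\0\end{bmatrix}\approx(U_1\oplus U_2)\Gamma_1 .
\]
Consider the nearly unitary matrix $P^*(U_1\oplus U_2)\Gamma$. Its first block column is $\approx\left[\begin{smallmatrix}V_1\\0\end{smallmatrix}\right]$, so by orthogonality its $(1,2)$ block is $\approx0$. Its $(2,2)$ block is $\approx V_2$ by step 4. Thus $V_2$ is nearly unitary and $P\approx(U_1\oplus U_2)\Gamma(V_1\oplus V_2)^*$. Replace the factors by the nearby unitary matrices and use (\ref{eq:polar}).
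\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $e=u=\eps/\poly(m)$, so that $\log(1/u)=O(b)$. Use Corollary~\ref{cor:eig} for $\mathbf{eig}$ in Algorithms $\mathbf{svd}$ and $\mathbf{csd}$. Regularity absorbs the constant factors in the order and the word length.
\end{proof}

\section{On numerical stability}\label{sec:stable}

The division in step 4 of $\mathbf{update}$ is what forces longer words. In a single precision we avoid it by reducing all the way to tridiagonal form and accumulating the rotations. The following lemma is Sch\"onhage's reduction \cite{schonhage}, whose stability was proved by Sobczyk \cite{sobczyk}. We include a short proof based on Section~\ref{sec:reduce}.

\begin{lem}\label{lem:trid}
Let $A$ be Hermitian of order $n$, a power of two, with $\|A\|\le1$. At cost $O(\mu(n)\log n)$ one can compute a tridiagonal $T$ and a matrix $Q$ such that $\|Q-Q_0\|$ and $\|A-Q_0TQ_0^*\|$ are at most $\poly(n)u$ for some unitary $Q_0$.
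\end{lem}

\begin{proof}
The matrix $A$ is $(n/2,1)$-banded. A $(2\beta,1)$-banded matrix is $(\beta,3)$-banded, and two passes of $\mathbf{narrow}$ make it $(\beta,1)$-banded. So $O(\log n)$ passes suffice. Each costs $O((n/\beta)^2\mu(\beta))=O(\mu(n))$, and the errors of the rotations add.

The rotations in one sweep act on disjoint pairs of block rows, so the sweep is a unitary matrix of block bandwidth one. Multiply the sweeps of a pass, at most $n/\beta$ in number, along a balanced binary tree. A product of $k/\beta$ sweeps is block tridiagonal with blocks of order $k$. Two such matrices are multiplied at cost $O((n/k)\mu(k))$, and there are $O(n/k)$ multiplications at that level. By (\ref{eq:geom}), the pass is accumulated at cost $O(\mu(n))$. Its error obeys (\ref{eq:rec}) with $e=u$. Finally, multiply the $O(\log n)$ resulting matrices together.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
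Use the flop model with an exponent $\alpha'$ strictly between $\omega$ and $\alpha$. To implement $\mathbf{eig}$, pad as in Corollary~\ref{cor:eig}, divide by $4$, and apply Lemma~\ref{lem:trid}. Then run $\mathbf{band}$ with $\beta=1$, solving its update problems by $\mathbf{secular}$. Lemma~\ref{lem:band} applies with $e=O(n^3u)$ and $a=O(\log n+\log\log(1/u))$. Multiplying out the factors of $V$, and then multiplying by $Q$, costs $O(\mu(n))$ and adds an error $\poly(n)u$.

The result is a $\poly(n)u$-diagonalization, obtained with $O(n^{\alpha'}\log n+n^2\log\log(1/u))$ flops. Section~\ref{sec:csd} converts it to the SVD and the CSD.
\end{proof}

\section{On optimality}\label{sec:converse}

Demmel, Luo, Schneider, and Wang \cite{dlsw} read a matrix product from the eigenvectors of a nonsymmetric matrix with three block rows. We use a symmetric, perturbative version of that device and embed it in a matrix that is unitary to working accuracy.

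\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $F$ and $B$ be the integer matrices. Define $G(k,j)=(n+j-k)B(k,j)$ and
\[
E=\begin{bmatrix}0&F&0\\F^T&0&G\\0&G^T&0\end{bmatrix},\qquad
H=\diag(1,2,\dots,3n)+tE,\qquad
X=\begin{bmatrix}I&\xi H\\-\xi H&I\end{bmatrix}.
\]
The matrices $E$, $F$, and $B$ have norms at most $\rho=3n^22^b$. Let $t$ and $\xi$ be the largest powers of two with $t\le\kappa/\rho^3$ and $\xi\le\kappa t^3/n^3$, where $\kappa$ is a small absolute constant. The spectrum of $H$ lies in $[\frac12,4n]$, and $X^*X=I+\xi^2(H^2\oplus H^2)$. Call the algorithm with $p=q=3n$ and $\eps=16n^2\xi^2$, so that $\|X^*X-I\|\le\eps$.

The $(2,1)$ block of the resulting decomposition gives
\[
\|H-U_2(S/\xi)V_1^*\|\le e:=2\eps/\xi=32n^2\xi .
\]
Fix $j\le n$ and put $J=2n+j$. By Weyl's inequality, the diagonal entries of $S/\xi$ are within $2t\rho$ of $1,\dots,3n$ in some order. Let $\sigma$ be the entry near $J$, which is identified by rounding. Let $w$ and $v$ be the corresponding columns of $U_2$ and $V_1$. Then $\|Hv-\sigma w\|\le e$ and $\|Hw-\sigma v\|\le e$, so $\|(H^2-\sigma^2I)v\|=O(ne)$. Since $H+\sigma I\succeq\frac12I$,
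\[
\|(H-\sigma I)v\|=O(ne)\le t^3 .
\]

For $i\ne J$ we have $|\sigma-i|\ge\frac12$, so the entries of $v$ other than $v_J$ form a vector of norm $O(t\rho)$. Thus $x=v/v_J$ is within $O(t\rho)$ of the $J$th coordinate vector, and
\[
(\sigma-i)x_i=t(Ex)_i+r_i,\qquad\|r\|=O(t^3).
\]
In the middle block row, $Ex$ is within $O(t\rho^2)$ of column $j$ of $G$. Also $\sigma-(n+k)=(n+j-k)(1+O(t\rho))$. So the middle block of $x$ is within $O(t^2\rho^2)$ of $tB(:,j)$. The first block row now gives
\[
(\sigma-i)x_i=t^2(FB)(i,j)+O(t^3\rho^3),\qquad i\le n .
\]
In particular $x_i=O(t^2\rho^2)$, and $\sigma$ may be replaced by $J$ within the same error. Hence
\[
t^{-2}(J-i)\,v_i/v_J=(FB)(i,j)+O(\kappa).
\]
Using the computed $V_1$ changes the left side by $O(n\eps/t^2)=O(\kappa)$. For small $\kappa$, rounding to the nearest integer recovers $(FB)(i,j)$. Building $X$ and decoding the answer take $O(n^2)$ operations on numbers of $O(b+\log n)$ bits.
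\end{proof}

The proof passes through approximate singular vectors and eigenvectors of $H$, so the converse holds for the other two problems in Theorem~\ref{thm:main} as well.

\appendix
\section{Additional proofs}

\subsection{Proof of Lemma~\ref{lem:qr}}\label{app:qr}

A call on $k$ columns returns $R$ and two matrices $W,Y$ with $k$ columns, which represent $P=I-WY^*$. For $k=1$, $Y$ is the unit Householder vector, or zero if the column vanishes, and $W=2Y$.

For $k>1$, split the columns in half and factor the left half to obtain $W_1,Y_1$. Replace the right half $A_2$ by $A_2-Y_1(W_1^*A_2)$. Factor the part of it that lies below the finished rows, and pad the resulting $W_2,Y_2$ with zero rows on top. Return
\[
W=[\,W_1\ \ \ W_2-W_1(Y_1^*W_2)\,],\qquad Y=[\,Y_1\ \ Y_2\,].
\]
Apart from the rounding errors of this step, $P=P_1P_2$.

Let $E(k)$ bound both $\|P-Q_0\|$ and $\|A-Q_0R\|$, where $P$ is evaluated exactly from the stored factors and $Q_0$ is a suitable unitary matrix. An active submatrix of $A$, or a column of $W$, is multiplied $O(\log r)$ times by matrices within $E$ of unitary ones. As long as $E\le1/r$, its norm therefore stays $O(1)$, and the rounding errors of each call are at most $\poly(r)u$. Taking for $Q_0$ the product of the unitary matrices of the two halves gives (\ref{eq:rec}) with $e=u$. Hence $E\le\poly(r)u\le1/r$ throughout.

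There are $O(r/k)$ calls of width about $k$, each with $O(r/k)$ products of order $k$. By (\ref{eq:geom}) the cost is $O(\mu(r))$. One more product forms $Q=I-WY^*$. \qed

\subsection{Proof of Lemma~\ref{lem:root}}\label{app:root}

\emph{Shifting the origin.} For $j<n$, put $\Delta=d_{j+1}-d_j$, and let $(k,\sigma)$ be either $(j,1)$ or $(j+1,-1)$. For $j=n$, put $\Delta=4$ and $(k,\sigma)=(n,1)$. Define
\[
\delta_i=\sigma(d_i-d_k),\qquad g(\tau)=\sigma+\sum_i\frac{z_i^2}{\delta_i-\tau},\qquad h(\tau)=\frac{g(\tau)}{\tau g'(\tau)} .
\]
The function $g$ increases on $(0,\Delta)$ and vanishes at $\tau_*=\sigma(\lambda_j-d_k)$. Every $\delta_i$ is either nonpositive or at least $\Delta$. So for $0<\tau\le\frac34\Delta$,
\begin{equation}\label{eq:sep}
|\delta_i-\tau|\ge\max\bigl(\tau/3,\ |\delta_i|/4\bigr),\qquad\zeta\le\tau\sqrt{g'(\tau)}\le3 .
\end{equation}
The lower bound $\zeta$ comes from the term $i=k$ of $g'$. All evaluations take place in this range of $\tau$. By (\ref{eq:sep}), the differences $\delta_i-\tau$ are computed with relative error of the order of the precision in use.

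\medskip\noindent
\emph{Evaluation with short numbers.} The cancellation in $g$ can be confined to one constant, an idea used for a different purpose in \cite{jsb}. At precision $u$, sort the $|\delta_i|$, and for every final segment $F$ of the list that omits $k$ compute
\[
B_F=\sigma+\sum_{i\in F}z_i^2/\delta_i .
\]
This takes $O(n\log(2n))$ operations.

Now let $v\ge u$ be a precision with $nv$ small, and let $\tau$ be representable in it. Round the $z_i$ and $\delta_i$ to precision $v$, and let $F$ begin at the first rounded $|\delta_i|$ that exceeds $\tau$. Then $|\delta_i|\ge\tau/2$ for $i\in F$, and $|\delta_i|\le2\tau$ otherwise. At precision $v$, evaluate $g'(\tau)$ and
\[
g(\tau)=B_F+\sum_{i\notin F}\frac{z_i^2}{\delta_i-\tau}+\sum_{i\in F}\frac{\tau z_i^2}{\delta_i(\delta_i-\tau)} .
\]
Each summand has relative error $O(v)$ and modulus at most $3\tau z_i^2/(\delta_i-\tau)^2$. So the moduli add up to at most $3\tau g'$, and $|B_F|\le|g|+3\tau g'$.

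By the Cauchy--Schwarz inequality, $\sum_iz_i^2/|\delta_i-\tau|\le\sqrt{g'}$, and hence $1\le|g|+\sqrt{g'}$. The stored $B_F$ therefore has error $O(nu)(1+3\sqrt{g'})=O(nu)(|g|+\sqrt{g'})$. The value of $g'$ has relative error $O(nv)$. Consequently $O(n)$ operations at precision $v$ give $\hat h$ with
\begin{equation}\label{eq:eval}
|\hat h-h(\tau)|\le C_1nv\,(1+|h(\tau)|)+\frac{C_1nu}{\tau\sqrt{g'(\tau)}},
\end{equation}
where $C_1$ is absolute.

\medskip\noindent
\emph{Bisection.} Let $v_0$ be a sufficiently small constant multiple of $1/n$. By (\ref{eq:sep}) and the choice of $\zeta$, evaluation at precision $v_0$ gives $|\hat h-h|\le10^{-3}(2+|h|)$.

Suppose that $|\tau-\tau_*|\ge\tau/100$. On the interval of length $\tau/100$ leading from $\tau$ towards $\tau_*$, (\ref{eq:sep}) shows that $g'\ge g'(\tau)/1.03^2$. So $|h(\tau)|\ge0.009$, and $\hat h$ has the sign of $\tau-\tau_*$. In other words,
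\begin{equation}\label{eq:sign}
\hat h\ge0\ \Rightarrow\ \tau_*\le1.01\tau,\qquad\hat h<0\ \Rightarrow\ \tau_*\ge0.99\tau .
\end{equation}
For $j<n$, evaluate once at the rounded value of $\Delta/2$ with origin $d_j$, and switch to origin $d_{j+1}$ if $\hat h<0$. Afterwards $\tau_*\le0.51\Delta$. The same inequality holds for $j=n$, since then $\tau_*\le\|z\|^2\le1$. From $g(\tau_*)=0$ and (\ref{eq:sep}) we get $z_k^2/\tau_*\le1+4/\zeta$, so $\tau_*\ge\zeta^3/5$.

Start with $a=\zeta^3/8$ and with $a'$ the rounded value of $0.6\Delta$. Evaluate at the rounded value of $\sqrt{aa'}$, and let that point replace $a'$ if $\hat h\ge0$ and $a$ otherwise. By (\ref{eq:sign}), the inequalities $0.99a\le\tau_*\le1.01a'$ are preserved. Each step halves $\log(a'/a)$, up to an error $O(v_0)$. After $O(\log\log(1/u))$ steps, $a'\le1.01a$. Then $\tau_0=a$ has relative error at most $1/24$.

\medskip\noindent
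\emph{Newton's method.} Iterate $\tau_{l+1}=\tau_l(1-\hat h(\tau_l))$, and put $e_l=|\tau_l/\tau_*-1|$. The weights $w_i=z_i^2/((\delta_i-\tau)^2g'(\tau))$ sum to one, and expanding $g(\tau)-g(\tau_*)$ gives
\[
\tau(1-h(\tau))-\tau_*=(\tau-\tau_*)^2\sum_i\frac{w_i}{\delta_i-\tau_*} .
\]
By (\ref{eq:sep}), an exact step has relative error at most $3e_l^2$. While $e_l\le\frac18$, we have $\tau_l\le\frac34\Delta$, $|h(\tau_l)|\le1$, and $\tau_l\sqrt{g'(\tau_l)}\ge\frac12\tau_*\sqrt{g'(\tau_*)}$. So by (\ref{eq:eval}), a step at precision $v$ satisfies
\[
e_{l+1}\le3e_l^2+C_2nv+\frac\nu4,\qquad\nu=\frac{4C_2nu}{\tau_*\sqrt{g'(\tau_*)}},
\]
with an absolute constant $C_2\ge1$. By (\ref{eq:sep}) and the choice of $\zeta$, $\frac43C_2nu\le\nu\le\frac1{24}$.

Put $\rho_l=2^{-2^l}/12$, and use precision $v=\max(u,v_0\rho_{l+1})$ in step $l$. We may assume $C_2nv_0\le\frac12$, so that
\[
e_{l+1}\le3e_l^2+\tfrac12\rho_{l+1}+\nu .
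\]
If $e_l\le\rho_l+2\nu$, then $e_l\le\frac18$ and $3e_l^2\le6\rho_l^2+24\nu^2\le\frac12\rho_{l+1}+\nu$. Since $e_0\le\rho_0$, induction gives $e_l\le\rho_l+2\nu$ for all $l$.

Stop at $l=\lceil\log_2\log_2(1/u)\rceil$, where $\rho_l\le u\le\nu$, and set $\hat\lambda_j=d_k+\sigma\tau_l$. For every $i$,
\[
|\tau_l-\tau_*|\le3\nu\tau_*=\frac{12C_2nu}{\sqrt{g'(\tau_*)}}\le12C_2nu\,\frac{|\delta_i-\tau_*|}{z_i},
\]
which is (\ref{eq:root}). The other claims about $\hat\lambda_j$ follow from $0<\tau_l\le\frac34\Delta$ and (\ref{eq:sep}).

\medskip\noindent
\emph{Cost.} In the flop model, perform every step at precision $u$, which only decreases the errors. There are $O(\log\log(1/u))$ evaluations of $O(n)$ flops each, besides the sorting.

In the bit model, $\log n=O(b)$, and the preparation costs $O(n\log(2n)\M(1,b))$. Bisection uses $O(\log b)$ evaluations with words of $O(\log(2n)+\log b)$ bits, exponents included. Newton step $l$ uses words of $O(2^l+\log(2n)+\log b)$ bits. Each of these word lengths is $O(b)$, and their sum is $O(b\log(2n))$. By regularity, an operation on words of $x=O(b)$ bits costs $O(x\M(1,b)/b)$. The total is $O(n\log(2n)\M(1,b))$. \qed

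\end{document}
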